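\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ext}{\mathrm{Ext}}
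\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\title[Quantum multiplication and sheaves on plane curves]{Modularity of quantum multiplication on the moduli spaces of stable sheaves supported on plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Moduli space of sheaves; Quantum cohomology; Eisenstein series; $\chi$-independence}
\subjclass[2020]{14N35, 14D20, 14H40, 11F11.}

\begin{abstract}
Let $\rM(d,\chi)$ be the moduli space of stable sheaves with Hilbert polynomial $dm+\chi$ on the projective plane, where $d\ge 3$ and $\chi$ are coprime. We compute the quantum multiplication by divisors on $\rM(d,\chi)$ in all curve classes contracted by the support map. Its matrix entries are finite sums of constants and Eisenstein series for $\Gamma_1(d)$, and a change of $\chi$ acts on them by a diamond operator. In particular, the cup products with the theta divisor on the spaces $\rM(d,\chi)$, whose cohomology rings are in general not isomorphic, are the values of a single operator at the cusps $\chi/d$.
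\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
Fix $d\ge 3$. For $\chi$ prime to $d$, let $\rM_\chi:=\rM(d,\chi)$ be the moduli space of stable sheaves on $\PP^2$ with Hilbert polynomial $dm+\chi$. It is a smooth projective variety of dimension $n=d^2+1$ and Picard number two (\cite{LP93}). The Fitting map
\[
\pi:\rM_\chi\longrightarrow B:=|\cO_{\PP^2}(d)|
\]
compactifies a family of Picard varieties of curves of genus $g=\binom{d-1}{2}$.

Chung and Moon computed the cohomology ring of $\rM(4,1)$ and asked for the ring structure in general, with a view toward curve counting and theta divisors (\cite{CM17}). Minimal generators were later found for all $d$ (\cite{PS22}), and the rings were computed for $d\le 5$ (\cite{KLMP24}). Recently Zhao proved the $P=C$ conjecture, which describes the perverse filtration of $\pi$ in terms of the generators (\cite{Zha26}).

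This work has uncovered a discrepancy. The cohomology of $\rM_\chi$, together with its perverse filtration, does not depend on $\chi$ (\cite{MS23}), as curve counting predicts. The ring does depend on it: $\rH^*(\rM_\chi)$ and $\rH^*(\rM_{\chi'})$ are isomorphic graded algebras only if $\chi\equiv\pm\chi'$ modulo $d$ (\cite{LMP23}). One response is to pass to the associated graded ring of the perverse filtration, which discards the difference (see \cite{BMSY25}). We want to account for the difference.

\begin{problem}\label{prob}
Find one structure, depending only on $d$, from which the multiplications on all the spaces $\rM(d,\chi)$ can be recovered.
\end{problem}

We solve this problem for multiplication by divisors, in every degree $d$. The canonical class of $\rM_\chi$ is pulled back from $B$ (\cite[Lemma 3.1]{Woo13}). Hence the rational curves in the fibers of $\pi$ define a graded deformation of the cup product. We compute the deformed multiplication by divisors and show that it is modular, with the different values of $\chi$ appearing at different cusps.

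\subsection{Main result}
Let $\alpha:=\pi^*c_1(\cO_B(1))$. If $\cF$ is a universal sheaf and $p:\rM_\chi\times\PP^2\to \rM_\chi$ is the projection, then $c_1(Rp_*\cF(m))$ is a polynomial in $m$. Put
\[
\Theta:=-c_1(Rp_*\cF(m))\big|_{m=-\chi/d}\in \rH^2(\rM_\chi).
\]
This class is independent of the choice of $\cF$, and the isomorphism $\otimes\,\cO(1):\rM_\chi\to\rM_{\chi+d}$ preserves it. It restricts to the principal polarization of a smooth fiber. So it is $\pi$-ample, and $\alpha,\Theta$ span $\rH^2(\rM_\chi)$. The \emph{fiberwise quantum product} is defined by
\[
(\gamma_1\star\gamma_2,\gamma_3)=\sum_{\pi_*\beta=0}\langle\gamma_1,\gamma_2,\gamma_3\rangle_{0,\beta}\,\big((-1)^{d-1}q\big)^{d\,\Theta\cdot\beta}.
\]
Since $\alpha\star$ is the cup product with $\alpha$, the operator to compute is $\Theta\star$.

For $\theta\in\frac1d\ZZ$ and $r\ge2$, let
\begin{equation}\label{eqn:eis}
G_r^{\theta}(q):=-\frac{B_r(\{\theta\})}{r}+\sum_{0\ne\nu\in\theta+\ZZ}\sgn(\nu)\,\nu^{r-1}\frac{q^{d|\nu|}}{1-q^{d|\nu|}},
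\end{equation}
where $B_r$ is the Bernoulli polynomial and $\{\theta\}$ is the fractional part. Unless $r=2$ and $\theta\in\ZZ$, this is a modular form of weight $r$ for $\Gamma_1(d)$ (Lemma \ref{lem:eis}).

\begin{theorem}[Theorems \ref{thm:modular} and \ref{thm:chi}]\label{thm:main}
There are finitely many operators $\Lambda$ and $\Omega_{a,r}$ $(0\le a<d$, $r\ge2)$ on $\rH^*(\rM_1)$, with $\Omega_{0,2}=0$, which have the following property. For every $\chi$ prime to $d$ there is an isomorphism $\Phi_\chi:\rH^*(\rM_1)\to\rH^*(\rM_\chi)$ such that
\[
\Phi_\chi^{-1}\circ(\Theta\star)\circ\Phi_\chi=\Lambda+\sum_{a,r}G_r^{a\chi/d}(q)\,\Omega_{a,r}.
\]
The map $\Phi_\chi$ is given by an algebraic correspondence over $B$. It preserves the grading, the unit, the Poincar\'e pairing and the multiplication by $\alpha$.
\end{theorem}

Let $\mathbf{\Theta}$ denote the operator $\Theta\star$ of $\rM_1$. Its entries lie in the graded ring of modular forms for $\Gamma_1(d)$. The group $\Gamma_0(d)$ acts on this ring, weight by weight, through the diamond operators.

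\begin{corollary}\label{cor:cusp}
Let $\gamma\in\Gamma_0(d)$ have first column $(\chi,d)$, so that $\gamma\infty=\chi/d$. Then $\Phi_\chi$ identifies $\mathbf{\Theta}|\gamma$ with the operator $\Theta\star$ of $\rM_\chi$. In particular, the cup product with $\Theta$ on $\rM_\chi$ is the value of $\mathbf{\Theta}$ at the cusp $\chi/d$:
\[
\Phi_\chi^{-1}\circ(\Theta\,\cup)\circ\Phi_\chi=\Lambda-\sum_{a,r}\frac{B_r(\{a\chi/d\})}{r}\,\Omega_{a,r}.
\]
\end{corollary}

The operators $\Omega_{a,r}$ come from explicit cycles. For $0\le a<d$ and $0\neq\nu\in a\chi/d+\ZZ$ we construct an $(n-1)$-cycle $\Omega_a(\nu)$ on $\rM_\chi\times_B\rM_\chi$ (Definition \ref{def:Omega}). For $a>0$ it lies over the unions of two curves of degrees $a$ and $d-a$. For $a=0$ it lies over the curves with a singular point on a fixed line. Put
\[
\kappa_0=\tfrac32,\qquad \kappa_a=\tfrac12(-1)^{a(d-a)}\quad(0<a<d).
\]

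\begin{theorem}[Theorem \ref{thm:twopoint}]\label{thm:formula}
On $\rH^*(\rM_\chi)$,
\begin{equation}\label{eqn:formula}
\Theta\star\;=\;\Theta\cup\;+\sum_{a=0}^{d-1}\kappa_a\sum_{0\ne\nu\in a\chi/d+\ZZ}|\nu|\,\frac{q^{d|\nu|}}{1-q^{d|\nu|}}\;\Omega_a(\nu).
\end{equation}
\end{theorem}

For $d=3$ the divisors generate the cohomology, so this determines the fiberwise quantum ring. For $d\ge4$ we do not determine the product of two arbitrary classes; see Conjecture \ref{conj}.

The closest earlier results concern other fibrations. Oberdieck and Pixton expressed fiberwise quantum multiplication by divisors on Hilbert schemes of points of elliptic surfaces through quasi-Jacobi forms (\cite{OP23}). Families of abelian varieties are studied in \cite{Obe26}, and Hitchin systems in \cite{Nes23,JT26}. For Calabi--Yau threefolds with a genus one fibration, Schimannek argued on physical grounds that different torsors over the Jacobian occur at different cusps of a modular curve (\cite{Sch21}). Corollary \ref{cor:cusp} is a theorem of this kind with fibers of arbitrarily large dimension, over a base which contains reducible and non-reduced curves.

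\subsection{Idea of proof}
Two sheaves on a curve $C$ which are joined by a rational curve have the same class in the Grothendieck group of $C$. This bounds the dimension of the locus of such pairs. The two-point Gromov--Witten class has dimension $n-1$, while the bound is $n$. We recover the missing unit from a Poisson structure on $\rM_\chi$, which localizes the class to a locus of dimension $n-1$. The class is then a cycle, and the generic points of its components lie over nodal curves with at most two components. There $\rM_\chi$ has a toric model. The model deforms to a variety whose compact curves lie in disjoint flopping projective spaces, and this gives Theorem \ref{thm:formula}.

The combination of a dimension bound with a generic deformation is due to Braverman, Maulik and Okounkov for symplectic resolutions (\cite{BMO11}). Our local computation is close to the hypertoric one of McBreen and Shenfeld (\cite{McS13}).

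The cycle $\Omega_a(\nu)$ is a sum over pairs of cells in a simplex of size $|\nu|$. The support theorem of Maulik and Shen implies that lattice translations act unipotently on the classes of such cycles. Hence $[\Omega_a(\nu)]$ is a polynomial in $\nu$, and \eqref{eqn:formula} becomes a sum of Eisenstein series.

Finally, $\Phi_\chi$ plays the role of tensoring with the fractional line bundle $\cO((\chi-1)/d)$. We build it from Hecke correspondences, of the kind used for Higgs bundles in \cite{HMMS22}. Near a reducible curve these correspondences are flops. The change of the cup product under the flops matches the change of the constant terms in \eqref{eqn:eis}.

\subsection{Stream of this paper}
Section \ref{sec:relevant} contains the dimension bound and the Hecke correspondences, and Section \ref{sec:model} the toric model. We compute the two-point classes in Section \ref{sec:twopoint} and prove modularity in Section \ref{sec:modular}. Section \ref{sec:chi} compares different values of $\chi$. The last section gives examples.

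\subsection*{Notation}
We work over $\CC$. Cycles and (co)homology have rational coefficients. A correspondence in $X\times X'$ acts from $X$ to $X'$. Correspondences are composed with supports, so a composite is a class in the Borel--Moore homology of the set-theoretic composite. We use the following symbols.
\begin{itemize}
\item $\ell,\ell'$: two fixed distinct lines in $\PP^2$.
\item $B^{\rm int}\subset B$: the open set of integral curves. Over it, $\rM_\chi$ is smooth and proper for \emph{every} $\chi$, and $\Theta$ is defined by a twisted universal sheaf. Elsewhere $\chi$ is always prime to $d$.
\item $U_\ell\subset B^{\rm int}$: the integral curves with no singular point on $\ell$. Similarly for $U_{\ell'}$.
\end{itemize}

\section{Relevant moduli spaces and correspondences}\label{sec:relevant}

\subsection{The support theorem}

\begin{proposition}[{\cite[Theorem 0.4]{MS23}, \cite[Corollary 1.3]{Yua23}}]\label{prop:support}
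Let $\beta$ be an ample class on a toric del Pezzo surface. Let $\rN$ be a moduli space of one-dimensional semistable sheaves of class $\beta$, all of which are stable. Then $\rN$ is smooth, and every fiber of $\pi:\rN\to|\beta|$ has dimension $p_a(\beta)$. The complex $R\pi_*\QQ$ is a direct sum of shifted intersection complexes with support $|\beta|$.
\end{proposition}

\begin{lemma}\label{lem:nil}
Let $\rN$ be such a space, a product of two of them, or a locally trivial family of them over $\PP^1$. Suppose that its support map has fibers of dimension at most $g$. Let $\Gamma_1,\dots,\Gamma_{2g+1}$ be self-correspondences of $\rN$ over the base, of dimension $\dim\rN$, which act by zero on the cohomology of a general fiber. Then their product acts by zero on $\rH^*(\rN)$.
\end{lemma}

\begin{proof}
Each $\Gamma_i$ defines an endomorphism of $R\pi_*\QQ$ (\cite{CH00}). On every perverse cohomology sheaf it vanishes generically, and hence everywhere by Proposition \ref{prop:support}. So it lowers the perverse filtration, which has at most $2g+1$ nonzero graded pieces.
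\end{proof}

\subsection{Linked sheaves}
Let $G_0(C)$ be the Grothendieck group of coherent sheaves on $C\in B$, tensored with $\QQ$.

\begin{definition}
Two sheaves on $C$, or two classes in $G_0(C)$, are \emph{linked} if their difference lies in the span of the classes $[\cO_p]$ with $p\in C\cap(\ell\cup\ell')$. A subset of $\rM_\chi\times_B\rM_{\chi'}$ is \emph{linked} if all its points are linked pairs.
\end{definition}

The span is finite-dimensional, because all points of a line contained in $C$ have the same class. Being linked is an equivalence relation, and the members of a flat family over $\PP^1$ are linked.

The closure of a linked locally closed set is linked. To see this, restrict to a smooth curve. A relation at a very general point gives a relation at the geometric generic point. After a finite base change we may apply the specialization homomorphism on $G_0$, and points of $\ell\cup\ell'$ specialize to points of $\ell\cup\ell'$.

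\begin{proposition}\label{prop:dim}
Let $Z\subset\rM_\chi\times_B\rM_{\chi'}$ be an irreducible linked subvariety. Then $\dim Z\le n$. If $Z$ lies over $B\setminus U_\ell$, then $\dim Z\le n-1$. In case of equality, a general curve in the image of $Z$ is nodal, transverse to $\ell'$, and of one of the following types:
\begin{enumerate}
\item[(I)] it is integral, and exactly one of its nodes is on $\ell$;
\item[(II)] it has two components, and it is transverse to $\ell$.
\end{enumerate}
The same holds with $\ell$ and $\ell'$ exchanged, and over $B^{\rm int}$ for arbitrary $\chi,\chi'$.
\end{proposition}

\begin{proof}
Let $C=\sum_{i=1}^c m_iC_i$, with $C_i$ integral of degree $d_i$ and geometric genus $g_i$. Let $A$ be the product of the Jacobians of the normalizations of the $C_i$. The group $\Pic^0(C)$ acts on $\pi^{-1}(C)$ and surjects onto $A$. By Riemann--Roch, $[F\otimes N]-[F]$ corresponds to the zero-cycle $\sum m_i\,c_1(N)\cap[C_i]$ for $N\in\Pic^0(C)$. The kernel of $A\to \mathrm{CH}_0(C)$ is finitely generated. So if $F\otimes N$ is linked to $F$, the image of $N$ lies in a fixed countable subgroup of $A$.

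Choose a subvariety $A'\subset\Pic^0(C)$ which is quasi-finite and dominant over $A$. If $Z'\subset\pi^{-1}(C)$ is a subvariety of mutually linked sheaves, then the action map $A'\times Z'\to\pi^{-1}(C)$ has countable fibers. Hence $\dim Z'\le g-\sum g_i$.

Integral plane curves of degree $d_i$ and geometric genus $g_i$ form a family of pure dimension $3d_i-1+g_i$, and the nodal curves are dense in it (\cite{Har86}). Thus, over the curves with given $(d_i,m_i,g_i)$,
\[
\dim Z\le\sum(3d_i-1+g_i)+g+\Big(g-\sum g_i\Big)=n-(c-1)-3\sum(m_i-1)d_i .
\]
This is $n$ for integral curves, $n-1$ for reduced curves with two components, and smaller otherwise.

These families of curves are $\mathrm{PGL}_3$-invariant. So, in a family of integral curves, having a singular point on $\ell$ is a condition of codimension one. Having two such points, or having one and being non-nodal or not transverse to $\ell'$, has codimension at least two. A general union of two integral curves is nodal and transverse to both lines. This gives the two types.
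\end{proof}

\subsection{Hecke correspondences}
Let $\cS:=\QQ[x_1^{\pm1},\dots,x_d^{\pm1}]^{S_d}$, graded by degree. For a Laurent polynomial $\rho$, let $\bar\rho$ be obtained by inverting all variables. If $C\in U_{\ell'}$, then $C\cap\ell'=p_1+\dots+p_d$ consists of smooth points of $C$. For $\rho=\sum\rho_\lambda x^\lambda\in\cS$ of degree $\chi'-\chi$, let $\Gamma_\rho$ be the closure in $\rM_\chi\times_B\rM_{\chi'}$ of the multivalued graph
\[
F\longmapsto\sum_\lambda\rho_\lambda\,\big[F\big(\textstyle\sum\lambda_ip_i\big)\big].
\]
Its support is linked, and its transpose is $\Gamma_{\bar\rho}$. We have
\begin{equation}\label{eqn:hecke}
\Gamma_\rho\circ\Gamma_{\rho'}=\Gamma_{\rho\rho'}.
\end{equation}
Indeed, this holds over $U_{\ell'}$, and there is no linked $n$-cycle over the complement. Translations act trivially on the cohomology of a Picard variety. So if $\deg\rho=0$ and $\rho(1,\dots,1)=1$, then $\Gamma_\rho$ is unipotent on $\rH^*(\rM_\chi)$ by Lemma \ref{lem:nil}.

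\section{A toric model of $\rM_\chi$ near a nodal curve}\label{sec:model}

Let $C\in B$ be a nodal curve which is either integral or a union $C_1\cup C_2$ of integral curves of degrees $a$ and $d-a$. In the second case put $k:=a(d-a)\ge2$ and $C_1\cap C_2=\{o_1,\dots,o_k\}$. Let $\delta$ be the number of remaining nodes. By Severi's theorem, the smoothing parameters $t_i$ of all the nodes are part of a coordinate system on a small ball $V\subset B$ around $C$. The model below is the standard uniformization of a compactified Jacobian (cf.\ \cite{OS79,DMS19}).

\subsection{Construction of the model}
Let $\TT$ be the toric surface glued from the planes $\mathrm{Spec}\,\CC[u_j,v_j]$, $j\in\ZZ$, by
\[
u_jv_{j+1}=1,\qquad u_jv_j=t .
\]
It has the symplectic form $du_j\wedge dv_j$, and a $\CC^*$-action with weight $1$ on $u_j$ and $-1$ on $v_j$. We label the fixed points by $j\in\ZZ$. The fiber $t=0$ is a chain of rational curves $R_j$, where $R_j$ joins $j$ to $j+1$. For $\xi\in\TT$ define an interval $I(\xi)$. It is $\{j\}$ at the fixed point $j$, it is $[j,j+1]$ on the open orbit of $R_j$, and it is $\mathbb{R}$ if $t\ne0$.

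On the family of curves $zw=t$ over the $j$-th chart, take the module with generators $e_1,e_2$ and relations
\[
ze_1=u_je_2,\qquad we_2=v_je_1 .
\]
Trivialize it by $z^{j-1}e_2$ where $z\neq0$, and by $w^{-j}e_1$ where $w\ne0$. These data glue over $\TT$. For $t\neq 0$ the two trivializations differ by the factor $u_0$. The fiber $t=0$ parametrizes the torsion-free extensions of the trivial line bundle across the node which have relative degree zero.

Choose a family $\cL$ of line bundles with Euler characteristic $\chi$ on the curves of $V$, parametrized by $V\times W$. Here $W$ is a ball which pull-back identifies with an open subset of $\Pic(\widetilde C)$, where $\widetilde C$ is the normalization. Trivialize $\cL$ near each node and replace it there by the module above. We obtain a family of sheaves with one parameter $\xi_i\in\TT$ for each node.

Suppose that $C=C_1\cup C_2$. The diagonal action of $\CC^*$ on $(\xi_1,\dots,\xi_k)$ does not change the sheaf $F$, since it is undone by rescaling on the side of $C_1$. If one of $t_1,\dots,t_k$ is nonzero, the support is integral and $F$ is stable. Otherwise the maximal subsheaf and the maximal pure quotient of $F$ on the first component have Euler characteristics
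\[
\chi(\cL|_{C_1})-k+\sum\min I(\xi_i)\quad\text{and}\quad\chi(\cL|_{C_1})-k+\sum\max I(\xi_i).
\]
So with $\theta:=a\chi/d-\chi(\cL|_{C_1})+k\notin\ZZ$, the stable sheaves are parametrized by
\[
X=X_\theta:=\Big\{\xi\in\TT^k\;\Big|\;\theta\in\sum I(\xi_i)\Big\}\Big/\CC^* .
\]
This is a smooth toric variety of dimension $2k-1$, locally of finite type. If $C$ is integral, let $X$ be a point. Put $Y:=X\times\TT^\delta$. Matching the parameters $t_i$ on $Y$ and on $V$, we get a holomorphic map
\[
\varphi:(Y\times_{(t_i)}V)\times W\longrightarrow\rM_\chi .
\]

\begin{lemma}\label{lem:chart}
The map $\varphi$ is a local isomorphism along the fiber over $C$. Every genus zero stable map to $\pi^{-1}(C)$ lifts to $Y\times\{\mathrm{pt}\}$ for a suitable $\cL$, and the lift is determined by the lift of one point.
\end{lemma}

\begin{proof}
Both sides are manifolds of dimension $n$. A vector in the kernel of $d\varphi$ is vertical over $V$. At a node where $F$ is not free, $(u_j,v_j)$ are coordinates on the versal deformation of the stalk, so these components of the vector vanish. The remaining directions are $W$ and the gluing parameters at the other nodes, modulo $\CC^*$ in the reducible case. They form $\rH^1(C,\mathcal{E}nd\,F)$, which injects into $\Ext^1(F,F)$. This proves the first assertion.

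As $\cL$ varies with fixed multidegree, the fibers over $C$ glue to a space $\widetilde J$. It parametrizes a sheaf $F\in\pi^{-1}(C)$ and a line bundle on $\widetilde C$, identified away from the nodes with relative degree zero at each node. The first homology of the dual graph acts on $\widetilde J$ by twisting the line bundle at the nodes. It is simply transitive on the fibers of $\widetilde J\to\pi^{-1}(C)$, so this map is a covering. A tree of rational curves therefore lifts, and its image in $\Pic(\widetilde C)$ is a point.
\end{proof}

Thus, locally, the moduli space of genus zero stable maps to the fibers of $\pi$ is the product of the corresponding space for $Y$ with a manifold. This identification respects the obstruction theories.

\subsection{Simplices}
Let $G=(G_1,G_2)$ be a pair of torsion-free sheaves of rank one on $C_1$ and $C_2$. Put
\[
\chi(G):=\chi(G_1)+\chi(G_2),\qquad\nu(G):=a\chi(G)/d-\chi(G_1).
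\]
We call $\nu(G)$ the \emph{size} of $G$. The extensions $0\to G_1\to F\to G_2\to0$ which are free at every $o_i$ form a torus of dimension $k-1$. They are stable exactly when $0<\nu(G)<k$. In this case let $T(G)\subset\rM_{\chi(G)}$ be the closure of the torus. Otherwise put $T(G)=0$.

Let a variable $y_i$ act by $y_iG:=(G_1(o_i),G_2(-o_i))$, and extend $T$ linearly. For $m\in\ZZ$ define
\begin{equation}\label{eqn:h}
h_m(y):=\frac1{2\pi\sqrt{-1}}\oint\frac{z^{m+k-1}\,dz}{\prod_i(z-y_i)},
\end{equation}
where the contour encloses the $y_i$ but not $0$. For $m\ge0$ this is the sum of all monomials of degree $m$. For $m<0$ it is $(-1)^{k-1}$ times the sum of the Laurent monomials of degree $m$ with all exponents negative. Put
\[
\Delta(G):=\sum_{m\in\ZZ}T(h_m(y)G).
\]
This sum is finite.

In the model, the fixed point $j\in\ZZ^k$ of $\TT^k$ carries a split sheaf $G^j_1\oplus G_2^j$ of size $\nu_j:=\theta-\sum j_i$. The components of the central fiber $X^0:=\{t=0\}\subset X$ correspond to the unit cubes in $\mathbb{R}^k$ which meet the hyperplane $\sum\lambda_i=\theta$. The cube with lowest vertex $j$ maps onto $T(G^j)$. So $\Delta(G^j)$ is the image of the following cycle $\Delta_j$ on $X^0$. If $\nu_j>0$, it is the sum of the components in the simplex $\{\lambda_i\ge j_i\}$ of the hyperplane. If $\nu_j<0$, it is $(-1)^{k-1}$ times the sum of those in the simplex $\{\lambda_i\le j_i\}$. Exchanging $C_1$ and $C_2$ keeps the simplex and reverses the sign of its size. Hence
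\begin{equation}\label{eqn:swap}
\Delta(G_2,G_1)=(-1)^{k-1}\Delta(G_1,G_2).
\end{equation}

We also need the pull-back of $\Theta$ to $Y$. On the factor $X$ it comes from an equivariant class on $\TT^k$, and such a class is determined by its weights at the fixed points. At $j$ the group rescales $G_1^j$, so up to an overall sign the weight is $a\chi/d-\chi(G_1^j)=\nu_j$. Therefore $\Theta$ is the polarization of $X_\theta$ as a GIT quotient. On a curve $R_j$ in one of the other factors, the family is the kernel of a surjection from a constant sheaf onto $\cO_{\rm node}\boxtimes\cO_{\PP^1}(1)$. So $\Theta\cdot R_j=1$.

\subsection{Curves and flops in the model}
For a curve class $\beta$ on $X$, let $\epsilon(\beta)$ be the degree of the principal $\CC^*$-bundle in the definition of $X$.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item A stable map to $X$ with $\epsilon\neq0$ has image in $X^0$, and
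\[
\sum_{\epsilon(\beta)\ne0,\ \Theta\cdot\beta=m}\ev_*[\Mbar_{0,2}(X,\beta)]^\vir=\sum_{j,\ l\ge1,\ l|\nu_j|=m}\frac{(-1)^{(l-1)k}}{l}\,\Delta_j\times\Delta_j
\]
as cycles on $X^0\times X^0$.
\item Let $\theta'=\theta+s\notin\ZZ$, and mark the objects on $X'=X_{\theta'}$ with a prime. Let $\Gamma$ be the closure of the graph of $X\dashrightarrow X'$. Then $\Gamma_*\Delta_j=\Delta_j'$.
\item Write $\Theta'$ also for the class on $X$ induced by the equivariant class $\Theta'$. In the Borel--Moore homology of $\Gamma\cup(X^0\times X'^0)$,
\[
\Theta'\circ\Gamma-\Gamma\circ\Theta'=(-1)^{k-1}\sum_j\frac{\sgn(\nu_j)-\sgn(\nu_j+s)}{2}\,(\nu_j+s)\,\Delta_j\times\Delta'_j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The sums are locally finite, and each assertion can be checked on bounded parts of $X$. So we may keep only the charts of $\TT$ with $|j|\le b$, for large $b$. Deform this surface by changing the gluing to $u_jv_j=t-\eta_j$. The result is projective over the affine surface $uv=\prod(t-\eta_j)$, where $u=u_b$ and $v=v_{-b}$. It equals this affine surface when the $\eta_j$ are distinct. Deform all $k$ factors and take the GIT quotient. We get a smooth family $X^\eta$, which we restrict to a general line through $\eta=0$.

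The products of $u$ on one factor with $v$ on the same or another factor are invariant functions. Where one of them is nonzero, the $\CC^*$-bundle is trivial and stability does not depend on $\theta$. Their common zero locus is proper over the $\eta$-line, and at $\eta=0$ it is contained in $X^0$. This locus contains all connected curves with $\epsilon\ne0$, as well as the exceptional locus of $X^\eta\dashrightarrow X'^\eta$.

For general $\eta$ the locus is a disjoint union of projective spaces $P_j\cong\PP^{k-1}$, one for each fixed point, with normal bundles $\cO(-1)^k$. The space $P_j$ is the quotient of the attracting or the repelling set of $j$, according to the sign of $\nu_j$. A line in $P_j$ has $\epsilon=\pm1$ and $\Theta$-degree $|\nu_j|$.

In the family of surfaces, the closure of the attracting line $\{v_j=0\}$ is given in a chart $j'>j$ by $u_{j'}v_{j'}=\eta_j-\eta_{j'}$. So its limit at $\eta=0$ is the reduced half-chain starting at $j$. The repelling line behaves in the same way. It follows that $[P_j]$ specializes to $\Delta_j$ if $\nu_j>0$, and to $(-1)^{k-1}\Delta_j$ if $\nu_j<0$.

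By the multiple cover formula of \cite[Theorem 0.6]{LLW10}, the two-point class of degree $l$ curves in $P_j\subset X^\eta$ is $(-1)^{(l-1)k}l^{-1}[P_j\times P_j]$. Specialization gives (1).

For general $\eta$, the map $X^\eta\dashrightarrow X'^\eta$ is the standard flop of those $P_j$ for which $\nu_j$ and $\nu_j+s$ have opposite signs. Its graph is the common blow-up. It sends $[P_j]$ to $(-1)^{k-1}[P'_j]$ for flopped $j$ (\cite[Section 2]{LLW10}). On the graph, the pull-back of $\Theta'$ from $X'^\eta$ minus its pull-back from $X^\eta$ is a combination of the divisors $P_j\times P'_j$. The coefficient is the degree of $\Theta'$ on a line of $P_j$, namely $\sgn(\nu_j)(\nu_j+s)$. The graph specializes to $\Gamma$ with no further component, because $\dim X^0\times X'^0=2k-2<\dim\Gamma$. This gives (2) and (3).
\end{proof}

\section{Two-point classes of $\rM_\chi$}\label{sec:twopoint}

\subsection{The cycles $\Omega_a(\nu)$}
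We extend the notation to $a=0$. In this case $G$ is a line bundle on the normalization of a curve $C$ whose only singularity is a node on $\ell$. We put $k=2$ and $y_iG:=G(o_i)$, where $o_1,o_2$ are the preimages of the node. Let $T(G)$ be the closure of the curve of line bundles on $C$ which pull back to $G$.

If $Z(G)$ is a cycle depending on $G$, we write $\bigcup_GZ(G)$ for the cycle that it sweeps out. Precisely, let $G$ run over the line bundles of given degrees on general curves of the relevant kind, with the two components ordered if $a>0$. Then push the resulting family forward and take the closure.

\begin{definition}\label{def:Omega}
For $0<a<d$ and $\nu\in a\chi/d+\ZZ$, let
\[
\Omega_a(\nu):=\bigcup_{\chi(G)=\chi,\ \nu(G)=\nu}\Delta(G)\times\Delta(G).
\]
For an integer $\nu>0$, let
\[
\Omega_0(\pm\nu):=\bigcup_G\,T(h_{\nu-1}(y)G)\times T(h_{\nu-1}(y)G),
\]
where the degree of $G$ is such that the cycle lies in $\rM_\chi\times\rM_\chi$. We put $\Omega_a(\nu)=0$ if $\nu\notin a\chi/d+\ZZ$.
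\end{definition}

These are linked cycles of dimension $n-1$. By \eqref{eqn:swap}, $\Omega_{d-a}(-\nu)=\Omega_a(\nu)$ for $a>0$. The curve $T(h_{\nu-1}(y)G)$ is the image of a chain of $\nu$ consecutive curves $R_j\subset\TT$.

\begin{theorem}\label{thm:twopoint}
For $m>0$, the following holds in the homology of $\rM_\chi\times\rM_\chi$:
\begin{multline*}
\sum_{\pi_*\beta=0,\ \Theta\cdot\beta=m}\ev_*[\Mbar_{0,2}(\rM_\chi,\beta)]^\vir\\
=\sum_{l\ge1}\frac1l\Big(3\,\Omega_0(m/l)+\sum_{a=1}^{d-1}(-1)^{(l-1)a(d-a)}\,\Omega_a(m/l)\Big).
\end{multline*}
\end{theorem}

For $\nu\in a\chi/d+\ZZ$ we have $(d-1)d\nu\equiv a(d-a)$ modulo $2$. With this congruence and the divisor axiom, Theorem \ref{thm:twopoint} gives \eqref{eqn:formula}.

\subsection{A cosection from the Poisson structure}
The next lemma is a Poisson version of the construction of Kiem and Li for holomorphic two-forms (\cite{KL13}).

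\begin{lemma}\label{lem:cosection}
Let $Z$ be a smooth variety and let $\varpi:\Omega_Z\to T_Z$ be skew-symmetric of constant rank. Let $f:\Sigma\to Z$ be a family of nonconstant stable maps, with relative differentials $\Omega_\Sigma$ and dualizing sheaf $\omega_\Sigma$. Suppose that $df\in\rH^0(f^*T_Z\otimes\Omega_\Sigma)$ takes values in $\mathrm{im}\,\varpi$. If $\psi\in\rH^0(f^*\Omega_Z\otimes\omega_\Sigma)$ satisfies $\varpi(\psi)=df$ in $f^*T_Z\otimes\omega_\Sigma$, then $\psi$ defines a surjection from the obstruction sheaf to the structure sheaf.
\end{lemma}

\begin{proof}
By Serre duality $\psi$ is a functional on $\rH^1(f^*T_Z)$. It is nonzero on each fiber because $df\ne0$. To descend it to the obstruction sheaf, it suffices to show that the image of $\psi$ in $\Omega_\Sigma\otimes\omega_\Sigma$ vanishes.

Locally on $\Sigma$, choose $\psi'\in f^*\Omega_Z\otimes\Omega_\Sigma$ with $\varpi(\psi')=df$. Then $\psi-\psi'$ has values in $\ker\varpi$. This kernel annihilates $\mathrm{im}\,\varpi$, so it maps to zero in $\Omega_\Sigma$. The image of $\psi'$ in $\Omega_\Sigma\otimes\Omega_\Sigma$ is the skew tensor $\varpi(\psi',\psi')$. Skew tensors vanish in $\Omega_\Sigma\otimes\omega_\Sigma$: at a node $zw=t$, the tensor $dz\otimes dw-dw\otimes dz$ maps to $-d(zw)\otimes dz/z=0$.
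\end{proof}

Let $D=3\ell$, an anticanonical divisor. Multiplication by its equation defines
\[
\varpi:\Omega_{\rM_\chi,F}=\Ext^1(F,F\otimes K_{\PP^2})\longrightarrow\Ext^1(F,F)=T_{\rM_\chi,F}.
\]
This is the usual Poisson tensor (\cite{Bot95}), and it is skew by the graded symmetry of the trace pairing. Over $U_\ell$ the sheaf $F$ is invertible on $C$ near $D$. So $\ker\varpi=\rH^0(\cO_{C\cap D})/\CC$ is a vector bundle pulled back from $U_\ell$.

Let $\Mbar$ be the space of two-pointed genus zero stable maps of degree $m$ to the fibers of $\pi$. It has virtual dimension $n-1$.

\begin{lemma}\label{lem:sigma}
On $\Mbar|_{U_\ell}$ the hypotheses of Lemma \ref{lem:cosection} hold with a unique $\psi$. We call the resulting cosection $\sigma$.
\end{lemma}

\begin{proof}
Uniqueness holds because $f^*\ker\varpi$ is trivial along $\Sigma$ and $\rH^0(\omega_\Sigma)=0$. So we may work locally on $\Mbar$. Let $\cF$ be the sheaf on $\Sigma\times\PP^2$ defined by $f$. The multidegree of $\cF|_{\Sigma\times p}$ is the same for all $p$ in the smooth locus of $C$, which is connected. After twisting by a line bundle on $\Sigma$, it is zero. Since $\Sigma$ has genus zero, $\cF|_D$ is then constant along $\Sigma$, and its Atiyah class in the direction of $\Sigma$ vanishes. By the sequence
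\[
0\to\cF\otimes K_{\PP^2}\to\cF\to\cF|_D\to0,
\]
the Atiyah class of $\cF$ in $\Ext^1(\cF,\cF\otimes\Omega_\Sigma)$ lifts to $\Ext^1(\cF,\cF\otimes K_{\PP^2}\otimes\Omega_\Sigma)$. The Atiyah class induces $df$, and the lift induces a section of $f^*\Omega_{\rM_\chi}\otimes\Omega_\Sigma$ which $\varpi$ maps to $df$.
\end{proof}

Next we describe $\sigma$ in the toric model. If $t_{i_0}\ne0$ for some $i_0\le k$, we can normalize $u_0=1$ in that factor. So over $U_\ell$ the model $Y$ is locally a product of copies of $\TT$ and a torus. We call a node $i$ \emph{active} for a stable map $f$ if $f$ is nonconstant in the $i$-th factor. For each active $i$, the symplectic form of that factor gives a cosection $\sigma_i$. These cosections are linearly independent at each point.

\begin{lemma}\label{lem:sigmalocal}
At each closed point of $\Mbar$ over $V\cap U_\ell$,
\[
\sigma=\sum_{i\ \mathrm{active}}\phi_i^{-1}\sigma_i .
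\]
Here $\phi_i$ is a holomorphic function on $\{t_i=0\}\subset V$. Up to a unit, it is the value of the equation of $D$ at the $i$-th node.
\end{lemma}

\begin{proof}
Let $C'$ be a curve with $t_i=0$, and let $o$ be the corresponding node. Up to a unit, $dt_i$ is the evaluation at $o$ on $T_{C'}B=\rH^0(\cO_{C'}(C'))$. Under Serre duality it is the image in $\rH^1(K_{\PP^2}|_{C'})$ of a generator of the socle of the local cohomology at $o$. Multiplication by the equation of $D$ sends it to the value of this equation at $o$, times the socle class in $\rH^1(\cO_{C'})$. The latter class is the vector field $\partial_i$ which changes the gluing at $o$. Thus $\varpi(dt_i)=\phi_i\partial_i$ at line bundles, and by density wherever $t_i=0$.

Take a component of $\Sigma$ on which $f$ is nonconstant in the $i$-th factor, with coordinate $u$ on the image curve. The $i$-th part of $df$ is $\partial_i\otimes d\log u$. Its contraction with the symplectic form is $dt_i\otimes d\log u$. On the other components both vanish. The formula follows from the uniqueness of $\psi$.
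\end{proof}

\subsection{Proof of Theorem \ref{thm:twopoint}}
Write $[\Mbar]^\vir$ as the intersection of a cone $\mathfrak C$, in a vector bundle $E$ surjecting onto the obstruction sheaf, with the zero section. The cone reduction theorem of \cite{KL13} says that the support of $\mathfrak C$ lies in the kernel of every surjective cosection, wherever that cosection is defined.

We use the topological form of cosection localization. Call a continuous section $\zeta$ of $E$ on $\Mbar$ \emph{admissible} if $\mathrm{Re}\,\sigma(\zeta)>0$ over $U_\ell$. Such sections exist, since a section over $U_\ell$ can be rescaled and extended by zero. They form a convex set, and they miss $\mathfrak C$ over $U_\ell$. Intersecting $\mathfrak C$ with $\zeta$ lifts $[\Mbar]^\vir$ to a class supported over $B\setminus U_\ell$. The lift does not depend on $\zeta$, and it commutes with restriction to analytic open sets.

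The image of $\ev$ is linked. By Proposition \ref{prop:dim}, the push-forward of the localized class is an $(n-1)$-cycle, whose multiplicities can be read off near curves of types (I) and (II). There we use Lemma \ref{lem:chart}, and we treat each curve class of $Y$ separately.

\emph{Type} (I). Here $Y=\TT^\delta$. Let the first node be the one on $\ell$. If some $i\ne1$ is active, choose $\zeta$ with $\sigma_i(\zeta)=\phi_i$ and $\sigma_{i'}(\zeta)=0$ for $i'\neq i$. This section is admissible, and it misses $\mathfrak C$ everywhere because $\phi_i$ is a unit. So the contribution is zero.

If only the first node is active, the moduli space is the product of $\Mbar_{0,2}(\TT,\beta)$ with a manifold on which $\phi_1$ is a function. Take $\zeta=\phi_1\zeta_1$ with $\sigma_1(\zeta_1)=1$. The localized class is then the product of the reduced class of $\Mbar_{0,2}(\TT,\beta)$ with $\mathrm{div}(\phi_1)$. This divisor is three times the locus where the node lies on $\ell$. By \cite[Theorem 1.1]{Mau09}, the reduced class pushes forward to $l^{-1}[R]\times[R]$ if $\beta=l[R]$ for a chain $R=R_j+\dots+R_{j+\nu-1}$, and to zero otherwise. Modulo the covering group there is one chain of each length $\nu$, and $\Theta\cdot R=\nu$. We obtain $\sum_l 3l^{-1}\Omega_0(m/l)$.

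\emph{Type} (II). Here $Y=X\times\TT^\delta$, and all $\phi_i$ are units. Let $\beta_0$ be the projection of the curve class to $X$.

Suppose first that $\epsilon(\beta_0)\ne0$. Then there are no stable maps over $U_\ell$, so the localized class is the virtual class. It vanishes if one of the $\delta$ other nodes is active, because $\sigma_i$ is then surjective everywhere. Otherwise it is given by Proposition \ref{prop:local}(1). The covering group acts simply transitively on the $j\in\ZZ^k$ with a given $\nu_j$. The terms with $\nu_j>0$ give the stated multiples of $\Omega_a$, and by \eqref{eqn:swap} those with $\nu_j<0$ give the multiples of $\Omega_{d-a}$. When $2a=d$, these are the two orderings in Definition \ref{def:Omega}.

Now suppose that $\epsilon(\beta_0)=0$. We show that the contribution vanishes. As $V$ is a ball, we can deform the $\phi_i$ to $1$ through units, and deform $\zeta$ along with them. Throughout this homotopy $\zeta$ misses $\mathfrak C$ over $U_\ell$, since $\mathfrak C\subset\bigcap\ker\sigma_i$. So we may replace $\sigma$ by $\sum\sigma_i$. It now suffices to find a cosection which is surjective everywhere and agrees with $\sum\sigma_i$ at the closed points over $U_\ell$. The factors $\TT^\delta$ have global symplectic forms, so we need only treat $X$, with $\beta_0\neq0$.

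The Poisson tensor of $\TT^k$ descends to $X$. It has constant rank, and its kernel is spanned by $d\mu$, where $\mu=t_1+\dots+t_k$ is the moment map. The function $\mu$ is constant along $\Sigma$, so $df$ takes values in the image of the tensor. The pull-back of the $\CC^*$-bundle to $\Sigma$ has total degree zero. Hence its Atiyah class in $\rH^1(\omega_\Sigma)$ vanishes, and it has a unique connection with values in $\omega_\Sigma$. Lift $df$ to $\TT^k$ by this connection and contract with the symplectic form. The resulting form annihilates the $\CC^*$-direction because $\mu$ is constant. So it is a section $\psi$ as in Lemma \ref{lem:cosection}. It is the unique such section, so over $U_\ell$ its cosection is $\sum_{i\le k}\sigma_i$. This completes the proof. \qed

\section{Modularity of the quantum multiplication}\label{sec:modular}

\subsection{Translations of cycles}
Fix $0\le a<d$. For $a>0$, number the points of $C\cap\ell'$ so that $p_1,\dots,p_a$ lie on $C_1$. Let $x_i$ act on $G$ by twisting with $p_i$. Then the ring
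\[
R:=\QQ[y_1^{\pm1},\dots,y_k^{\pm1},x_1^{\pm1},\dots,x_d^{\pm1}]^{S_k\times S_a\times S_{d-a}}\supset\cS
\]
acts on the line bundles $G$ by multivalued translations. It is graded by the change of the multidegree of $G$. Let $R_0$ be the part of degree zero. Let $J\subset R_0$ be the ideal of the point $\mathbf 1$ where all variables equal $1$. Let $R^{(e)}$ be the span of the homogeneous elements which raise the total Euler characteristic by $e$.

Fix a multidegree of $G$ for which $T(G)$ is a nonzero cycle on $\rM_\chi$. For $\rho\in R^{(\chi'-\chi)}$ define a cycle on $\rM_\chi\times\rM_{\chi'}$ by
\[
\langle\rho\rangle:=\bigcup_GT(G)\times\Delta(\rho\,G),
\]
where $\Delta$ means $T$ if $a=0$. For homogeneous $\rho'\in\cS$ we have
\begin{equation}\label{eqn:heckeaction}
\Gamma_{\rho'}\circ\langle\rho\rangle=\langle\rho'\rho\rangle .
\end{equation}
Indeed, both sides are $(n-1)$-dimensional classes with linked support over $B\setminus U_\ell$. So it suffices to compare them near curves of types (I) and (II). There the $p_i$ are disjoint sections of the smooth locus. Twisting by them is an isomorphism in type (I). In type (II) it is the map $X_\theta\dashrightarrow X_{\theta+s}$, and we apply Proposition \ref{prop:local}(2).

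\begin{proposition}\label{prop:unipotent}
If $\rho\in J^{2g+1}R^{(\chi'-\chi)}$, then $\langle\rho\rangle$ is homologous to zero in $\rM_\chi\times\rM_{\chi'}$.
\end{proposition}

\begin{proof}
For $a>0$ let $\rN:=\rM(a,1)\times\rM(d-a,1)$. For $a=0$ let $\rN$ be the family, over $o\in\ell$, of the moduli spaces of sheaves on $\mathrm{Bl}_o\PP^2$ with Euler characteristic $1$ and class $dH-2E$. This class is ample, so Lemma \ref{lem:nil} applies to $\rN$ in both cases. By direct sum or by push-forward, a point of $\rN$ determines a curve $C\in B\setminus U_\ell$ and a class in $G_0(C)$.

Choose a monomial $\rho_0$ in $x_1+\dots+x_a$, $x_{a+1}+\dots+x_d$ and their conjugates, such that $\rho_0G$ has the multidegree of a point of $\rN$. (If $a=0$, use only the second sum.) Consider the correspondences
\[
\bigcup_GT(G)\times\{\rho_0G\},\qquad\bigcup_{G'}\{G'\}\times\{\iota\, G'\},\qquad\bigcup_{G'}\{G'\}\times\Delta(\rho_1G'),
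\]
where $G'\in\rN$, $\iota\in J$ and $\rho_1\in R$. They go from $\rM_\chi$ to $\rN$, from $\rN$ to $\rN$, and from $\rN$ to $\rM_{\chi'}$. Each of them relates linked classes in $G_0(C)$. This is clear at general points, and it follows everywhere by specialization.

Compose the first correspondence, $2g+1$ correspondences of the second kind, and the third. The composite has dimension $n-1$ and linked support over $B\setminus U_\ell$. So it is determined near curves of types (I) and (II). There $\rN$ parametrizes torsion-free sheaves on the partial normalization of the curve at the $o_i$. The middle correspondences are sums of graphs of local isomorphisms. By Lemma \ref{lem:chart}, the outer ones are push-forwards of locally trivial families of toric varieties over $\rN$. Hence the composite is $\langle\rho_1\iota_1\cdots\iota_{2g+1}\rho_0\rangle$. Its class is zero by Lemma \ref{lem:nil}. This proves the assertion for $\rho\in\rho_0\bar\rho_0\,J^{2g+1}R^{(\chi'-\chi)}$.

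It remains to remove the factor $\rho_0\bar\rho_0$. Let $I$ be the ideal of $\mathbf 1$ in the degree zero part of $\cS$. By \eqref{eqn:heckeaction} and Lemma \ref{lem:nil} for $\rM_{\chi'}$, the class of $\langle\rho\rangle$ also vanishes for $\rho\in I^{2g+1}R^{(\chi'-\chi)}$. On the zero locus of $I$ all the $x_i$ are equal, so $\rho_0\bar\rho_0$ has no zero there. Therefore $\rho_0\bar\rho_0$ and $I^{2g+1}$ generate the unit ideal of $R_0$, and the proposition follows.
\end{proof}

The grading torus acts freely near $\mathbf 1$, and the Laurent polynomial ring is finite over $R$. So there is an integer $r_1$ such that every homogeneous element of $R$ which vanishes to order $r_1$ at $\mathbf 1$ lies in $J^{2g+1}R$. Thus, for homogeneous $\rho$ of a given multidegree, the class of $\langle\rho\rangle$ is a linear function of the Taylor polynomial of $\rho$ of order $r_1$.

For use in Section \ref{sec:chi} we allow a twist in the next statement. If $a>0$ and $\rho\in R^{(\chi'-\chi)}$, put
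\[
\Omega_a^\rho(\nu):=\bigcup_{\chi(G)=\chi,\ \nu(G)=\nu}\Delta(G)\times\Delta(\rho\,G).
\]

\begin{corollary}\label{cor:poly}
For $a>0$, the class of $\Omega_a^\rho(\nu)$ is a polynomial in $\nu\in a\chi/d+\ZZ$, of degree bounded independently of $\rho$. The class of $\Omega_0(\nu)$ is an even polynomial in $\nu$ with zero constant term.
\end{corollary}

\begin{proof}
We may assume that $\rho$ is homogeneous, and that it raises the size by $s$. Expanding both simplices gives
\[
\Omega_a^\rho(\nu)=\sum_{\mu,\mu'}\ \bigcup_{\nu(G)=\mu}T(G)\times T\big(\rho\,h_{\nu+s-\mu'}\,\bar h_{\nu-\mu}\,G\big),
\]
where $\mu$ and $\mu'$ run over the possible sizes in $(0,k)$. If $G'$ has size $\mu'$, then
\[
T(G')=\sum_{0\le m<\mu'}(-1)^m\Delta(e_m(y)G'),
\]
where $e_m$ is the elementary symmetric polynomial. So $\Omega_a^\rho(\nu)$ is a fixed finite sum of cycles $\pm\langle e_m\,\rho\,h_{\nu+s-\mu'}\,\bar h_{\nu-\mu}\rangle$. Each argument is homogeneous, with multidegree independent of $\nu$. By \eqref{eqn:h}, a Taylor coefficient of $h_m$ of order $r$ at $\mathbf 1$ is a polynomial in $m\in\ZZ$ of degree at most $k-1+r$. This proves the first assertion.

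For $a=0$ we have $\Omega_0(\nu)=\langle h_{\nu-1}\bar h_{\nu-1}\rangle$. With $y_1/y_2=e^{2z}$, the argument is $\sinh^2(\nu z)/\sinh^2z$. Its Taylor coefficients are even polynomials in $\nu$ which vanish at $0$.
\end{proof}

\subsection{Eisenstein series}

\begin{lemma}\label{lem:eis}
Let $q=e^{2\pi\sqrt{-1}\tau}$, and assume that $r\geq 3$ or $\theta\notin\ZZ$. Then $G_r^\theta$ is a modular form of weight $r$ for $\Gamma_1(d)$. If $\gamma\in\Gamma_0(d)$ has upper left entry $\chi$, then $G_r^\theta|\gamma=G_r^{\chi\theta}$.
\end{lemma}

\begin{proof}
The Lipschitz summation formula and the Fourier expansion of $B_r$ give
\[
G_r^\theta=\frac{(r-1)!}{(-2\pi\sqrt{-1})^r}\sum_{0\ne(m,m')\in d\ZZ\times\ZZ}\frac{e^{-2\pi\sqrt{-1}\,m'\theta}}{(m\tau+m')^r}.
\]
The matrix $\gamma$ preserves $d\ZZ\times\ZZ$ and multiplies $m'$ by $\chi^{-1}$ modulo $d$. This gives the transformation law. For $r=2$ we use Hecke summation. The non-holomorphic term is a multiple of $\sum_{m'\bmod d}e^{-2\pi\sqrt{-1}\,m'\theta}$, which is zero.
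\end{proof}

By Corollary \ref{cor:poly} we can define operators $\Omega^\chi_{a,r}$ on $\rH^*(\rM_\chi)$ by
\[
\kappa_a\,\nu\,\Omega_a(\nu)=\sum_{r\ge2}\nu^{r-1}\,\Omega^\chi_{a,r},
\]
and then $\Omega^\chi_{0,2}=0$. Let $\reg_\theta$ be the linear functional on polynomials in $\nu$ with $\reg_\theta(\nu^{r-1})=-B_r(\{\theta\})/r$ for $r\ge1$. Put
\begin{equation}\label{eqn:Lambda}
\Lambda^\chi:=\Theta\cup\;-\sum_{a=0}^{d-1}\kappa_a\,\reg_{a\chi/d}\big(\nu\,\Omega_a(\nu)\big).
\end{equation}
Substituting these definitions into \eqref{eqn:formula} and comparing with \eqref{eqn:eis}, we obtain the following.

\begin{theorem}\label{thm:modular}
On $\rH^*(\rM_\chi)$ we have $\Theta\star=\Lambda^\chi+\sum_{a,r}G_r^{a\chi/d}\,\Omega^\chi_{a,r}$. The sum is finite, and every series which occurs in it is a modular form for $\Gamma_1(d)$.
\end{theorem}

\section{Change of the Euler characteristic}\label{sec:chi}

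In this section we show that $\Lambda^\chi$ and $\Omega^\chi_{a,r}$ do not depend on $\chi$. We first prove that, after conjugation by Hecke operators, they are polynomials in $\chi$. A further normalization makes them periodic, and hence constant.

\subsection{Hecke operators and the theta divisor}
Let $L:=(x_1+\dots+x_d)/d\in\cS$, and let $\mathbb E$ be the set of $e\ge0$ with $1+e$ prime to $d$. We write $L^e$ also for $\Gamma_{L^e}$. For $e\in\mathbb E$, the map $L^e:\rH^*(\rM_1)\to\rH^*(\rM_{1+e})$ is an isomorphism, since its composites with $\bar L^e$ are unipotent.

Write $L^e=\sum(L^e)_\lambda x^\lambda$. If $\psi$ is a polynomial of degree $r$ in $\lambda$, then
\begin{equation}\label{eqn:polye}
L^{m-e}\sum_\lambda\psi(\lambda)(L^e)_\lambda x^\lambda=L^{m-e}\,\psi(x_1\partial_{x_1},\dots,x_d\partial_{x_d})\,L^e
\end{equation}
is a polynomial in $e$ of degree at most $r$, with coefficients in $\QQ(x_1,\dots,x_d)$. For given $a>0$, the monomial $x^\lambda$ raises the size by
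\[
s(\lambda)=\frac ad(\lambda_1+\dots+\lambda_d)-(\lambda_1+\dots+\lambda_a).
\]
Let $(L^e)_s\in R$ be the sum of the terms of $L^e$ with $s(\lambda)=s$.

A finitely supported function $c:\mathbb E\to\QQ$ \emph{has order $r$} if $\sum c_e\psi(e)=0$ for all polynomials $\psi$ of degree at most $r$. Given $c$, fix $m\in\mathbb E$ above its support and put
\[
\Omega_{a}^{e,s}(\nu):=\Omega_a^{\rho}(\nu)\quad\text{for}\quad\rho=L^{m-e}(L^e)_s .
\]
This is a cycle on $\rM_1\times\rM_{1+m}$. The proof of \eqref{eqn:heckeaction}, applied on both sides, gives
\begin{equation}\label{eqn:conj}
L^{m-e}\circ\Omega_a(\nu)\circ L^e=\sum_s\Omega_a^{e,s}(\nu-s)\quad(a>0),\qquad\Omega_0(\nu)\circ L^e=L^e\circ\Omega_0(\nu).
\end{equation}

\begin{proposition}\label{prop:defect}
If $c$ has order $3$, then the operator $\Xi:=\sum_ec_e\,L^{m-e}\circ(\Theta\cup)\circ L^e$ equals
\[
-\sum_{e}c_e\sum_{a=1}^{d-1}\kappa_a\sum_s\ \sum_{\nu\in a/d+\ZZ}\frac{\sgn(\nu)-\sgn(\nu+s)}2\,(\nu+s)\,\Omega_a^{e,s}(\nu).
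\]
\end{proposition}

\begin{proof}
Both sides are $(n-1)$-dimensional classes with linked support. By Proposition \ref{prop:dim} we may remove the curves containing $\ell'$ from $B$. To separate the branches of the Hecke correspondences, we label each branch by the divisor $\sum\lambda_ip_i$ on $\ell'$. Labels add under composition. They are finite over $B$, so the dimension bounds are unchanged. Then $\Xi$ lifts to a class in $\rH^{\BM}_{2n-2}(Z)$, for a linked closed set
\[
Z\subset(\rM_1\times_B\rM_{1+m})\times\mathrm{Sym}^m\ell' .
\]
Over $B^{\rm int}$ we take $Z$ to be the set of pairs admitting an inclusion $F\subset F'$, labeled by the support cycle of $F'/F$, which is required to lie on $\ell'$.

\emph{Step 1. The lifted class vanishes over $B^{\rm int}$.} Here all Euler characteristics are allowed, and $L^e$ is the $e$-th power of $L$ as in \eqref{eqn:hecke}. As a function on $\ZZ$, $c$ is a combination of translates of the fourth difference. So it suffices to show that $\mathrm{ad}(L)^4\Theta=0$ as a labeled class.

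Over $U_{\ell'}$, pass to the finite flat cover on which the $p_i$ are sections. Let $\Theta_\lambda$ be the pull-back of $\Theta$ under twisting by $\sum\lambda_ip_i$. The sheaf $F$ is invertible near the $p_i$, and $\cO_C(1)=\cO_C(\sum p_i)$. The sequences
\[
0\to F\to F(p_i)\to F(p_i)|_{p_i}\to0
\]
then show that $\Theta_\lambda$ is a polynomial in $\lambda$ of degree at most two. By \eqref{eqn:polye}, $\mathrm{ad}(L)^3\Theta$ vanishes over $U_{\ell'}$. Hence it is represented by a cycle whose components lie over curves of type (I) for the line $\ell'$.

Suppose that such a curve has $\delta$ nodes. For fixed $F$ and a fixed label, $F'$ can vary only at the node on $\ell'$, so it moves in a chain of rational curves. The component thus has dimension at most $(\dim B-\delta-1)+g+1=n-\delta$. So $\delta=1$. Since $Z$ is invariant under $\Pic^0(C)$, the fiber of the component over $C$ is a sum of labeled cycles
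\[
Z_N=\bigcup_{G\in\Pic(\widetilde C)}T(G)\times T(G\otimes N),\qquad N\in\Pic(\widetilde C),
\]
with $G$ of fixed degree.

We claim that $L$ commutes with each $Z_N$. The action of $L$ with supports has the form $L_*T(G)=\sum_{N'}b_{N'}T(G\otimes N')$, a finite labeled sum. The coefficients do not depend on $G$, because $L$ commutes with local sections of the relative $\Pic^0$. The duality $F\mapsto\mathcal{H}om(F,\cO_C)$ carries $L$ to its transpose and $T(G)$ to $T(G^{-1})$, and it preserves labels. So the transpose of $L$ sends $T(G)$ to $\sum b_{N'}T(G\otimes N'^{-1})$. Hence both $L\circ Z_N$ and $Z_N\circ L$ equal $\sum b_{N'}Z_{N\otimes N'}$. By the dimension count above, these composites have no other components. This proves Step 1.

\emph{Step 2. The multiplicities over reducible curves.} By Step 1, the lifted class is represented by a cycle over curves of type (II). Fix a component, a general point $(F,F')$ of it, and a small ball $O\subset\rM_1$ around $F$. Let $O^\circ\subset O$ be the part over $B^{\rm int}$. Its complement has codimension $k\ge2$. For each label, the part of $Z$ over $O^\circ$ is a graph, and
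\[
\rH^{\BM}_{2n-1}(O^\circ)=\rH^1(O^\circ)=0 .
\]
By the localization sequence, the $(n-1)$-cycles over $O\setminus O^\circ$ inject into $\rH^{\BM}_{2n-2}(Z|_O)$. So the multiplicities can be computed in this group. We are free to enlarge $Z$ by linked sets over the reducible curves.

Over $O$, the class $\Xi$ is a combination of composites $\Gamma'\circ\Theta'\circ\Gamma$. Here $\Gamma$ and $\Gamma'$ are the closures of the graphs of two twists $x^\lambda$ and $x^{\lambda'}$, and $\Theta'$ is the theta divisor of the middle space. Apply Proposition \ref{prop:local}(3) with $s=s(\lambda)$. The term $\Gamma\circ\Theta'$ vanishes because $\rH^2(O)=0$. By Proposition \ref{prop:local}(2), $\Gamma'$ preserves the simplices. Summing over $\lambda$, $\lambda'$ and $j$ gives the stated cycle. The factor $-\kappa_a=\frac12(-1)^{k-1}$ appears because the sum over $a$ counts both orderings of the two components.
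\end{proof}

\subsection{Comparison of the operators}

\begin{lemma}\label{lem:reg}
If $\theta,\theta+s\notin\ZZ$ and $P$ is a polynomial, then
\[
\sum_{\nu\in\theta+\ZZ}\frac{\sgn(\nu)-\sgn(\nu+s)}2P(\nu)+\reg_{\theta+s}\big(P(\nu-s)\big)=\reg_\theta(P)+\int_0^{-s}P(\nu)\,d\nu .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the polynomial with $Q(\nu+1)-Q(\nu)=P(\nu)$ and $\int_0^1Q=0$. Then $\reg_\theta(P)=-Q(\{\theta\})$. The corresponding polynomial for $P(\nu-s)$ is $Q(\nu-s)-\int_0^{-s}P$. The sum on the left telescopes to $Q(\{\theta+s\}-s)-Q(\{\theta\})$.
\end{proof}

\begin{proposition}\label{prop:polychi}
The operators $(L^{e})^{-1}\Lambda^{1+e}L^e$ and $(L^{e})^{-1}\Omega_{a,r}^{1+e}L^e$ on $\rH^*(\rM_1)$ are polynomials in $e\in\mathbb E$.
\end{proposition}

\begin{proof}
For $\Omega_{0,r}$ this follows from \eqref{eqn:conj}. Let $A^\chi$ be $\Lambda^\chi$, or $\Omega^\chi_{a,r}$ with $a>0$. It suffices to prove that $\sum c_eL^{m-e}A^{1+e}L^e=0$ for every $c$ of a fixed large order.

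Let $\Omega_a^{e,s}[i]$ be the coefficient of $\nu^i$ in the class of $\Omega_a^{e,s}(\nu)$. By Corollary \ref{cor:poly}, only boundedly many $i$ occur. We claim that
\begin{equation}\label{eqn:shape}
\sum_ec_e\,L^{m-e}A^{1+e}L^e=\sum_{a>0,\ i}\ \sum_ec_e\sum_s\psi_{a,i}(s)\,\Omega_a^{e,s}[i],
\end{equation}
with polynomials $\psi_{a,i}$ which do not depend on $c$, $m$ or $e$. For $A=\Omega_{a,r}$ this is \eqref{eqn:conj}. For $A=\Lambda$, combine \eqref{eqn:Lambda}, \eqref{eqn:conj} and Proposition \ref{prop:defect}. The term $a=0$ drops out because $\sum c_e=0$. The term of $(e,a,s)$ is $-c_e\kappa_a$ times the left side of Lemma \ref{lem:reg}, for $\theta=a/d$ and $P(\nu)=(\nu+s)\Omega_a^{e,s}(\nu)$. The right side of that lemma has the required form.

The class $\Omega_a^\rho$ is linear in $\rho$. So the term of $(a,i)$ in \eqref{eqn:shape} is the coefficient of $\nu^i$ in $\Omega_a^\rho(\nu)$ for
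\[
\rho=\sum_ec_e\,L^{m-e}\sum_s\psi_{a,i}(s)(L^e)_s .
\]
By \eqref{eqn:polye}, $\rho=0$ as soon as $c$ has order $\deg\psi_{a,i}$.
\end{proof}

Let $u$ be the unipotent operator $\Gamma_{L^d/(x_1\cdots x_d)}$ on $\rH^*(\rM_1)$. For $e\in\mathbb E$ define
\[
\Phi_{1+e}:=L^e\circ u^{-e/d}.
\]
The operator $u^{-e/d}$ is a polynomial in $u$ and $e$. The correspondence $\Gamma_{x_1\cdots x_d}$ is the isomorphism $\otimes\,\cO(1)$, so
\begin{equation}\label{eqn:periodic}
\Phi_{\chi+d}=(\otimes\,\cO(1))\circ\Phi_\chi .
\end{equation}
We use this relation to define $\Phi_\chi$ for negative $\chi$.

\begin{theorem}\label{thm:chi}
We have $\Phi_\chi^{-1}\Lambda^\chi\Phi_\chi=\Lambda^1$ and $\Phi_\chi^{-1}\Omega^\chi_{a,r}\Phi_\chi=\Omega^1_{a,r}$. The map $\Phi_\chi$ preserves the grading, the unit, the Poincar\'e pairing and the multiplication by $\alpha$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:polychi}, the conjugated operators are polynomials in $e=\chi-1\in\mathbb E$. Tensoring with $\cO(1)$ preserves $\Theta$ and the cycles $\Omega_a(\nu)$. So by \eqref{eqn:periodic} these polynomials have period $d$, and they are constant.

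In the same way, $\Phi_{1+e}^t\Phi_{1+e}=(u^t)^{-e/d}(\Gamma_{L\bar L})^eu^{-e/d}$ is a periodic polynomial in $e$, so it is the identity. The remaining properties hold for every $\Gamma_\rho$ with $\rho(\mathbf 1)=1$.
\end{proof}

Theorem \ref{thm:main} follows, with $\Lambda=\Lambda^1$ and $\Omega_{a,r}=\Omega^1_{a,r}$. Together with Lemma \ref{lem:eis} it gives Corollary \ref{cor:cusp}.

\section{Some Gromov--Witten invariants of $\rM_\chi$}\label{sec:examples}

\subsection{Cubic curves}
The space $\rM(3,1)$ is the universal cubic in $\PP^9\times\PP^2$. The hyperplane class $H$ of $\PP^2$ equals $3\Theta$ modulo $\alpha$. For $m\ge0$, a simplex of size $m+\frac13$ in a reducible cubic is the line component plus $m$ copies of the whole cubic.

Through seven general points there are $21$ reducible cubics. The line component contains a given one of the points for $6$ of them, and two given points for exactly one. There are also $6$ cubics through the points with a node on $\ell$. So the cycles $\Omega_1(m+\frac13)$ and $\Omega_0(\nu)$ have degrees $21m^2+12m+1$ and $6\nu^2$ on $H^2\otimes H^2\alpha^5$. Theorem \ref{thm:formula} and Corollary \ref{cor:poly} give
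\[
\begin{split}
(H\star H^2,H^2\alpha^5)&=\sum_{m\in\ZZ}(21m^2+12m+1)\frac{|3m+1|\,q^{|3m+1|}}{1-q^{|3m+1|}}+54\sum_{\nu\ge1}\frac{\nu^3q^{3\nu}}{1-q^{3\nu}}\\
&=q+21q^2+55q^3+157q^4+\cdots .
\end{split}
\]

\subsection{Higher degree}
Let $d\ge4$ and $N=\dim B$. A general net of curves contains no reducible curve, and it contains $3(d-1)$ curves with a node on $\ell$. For such a curve, the curves $T(G)$ are the images of the fibers of a topologically trivial $\PP^1$-bundle over the Picard variety of the normalization. The class $\Theta$ has degree one on the fibers and is a principal polarization along the base. Hence, for $1\le i\le g$,
\begin{multline*}
(\Theta\star\Theta^i,\ \Theta^{g+1-i}\alpha^{N-2})\\
=\int_{\rM_\chi}\Theta^{g+2}\alpha^{N-2}+9(d-1)\,i\,(g+1-i)\,(g-1)!\sum_{\nu\ge1}\frac{\nu^3q^{d\nu}}{1-q^{d\nu}} .
\end{multline*}
In particular, the operator $\mathbf{\Theta}$ is nonconstant for every $d\ge 3$. For the quartic space of \cite{CM17}, the coefficient of the series is $54\,i\,(4-i)$.

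The first two non-isomorphic cohomology rings occur for $d=5$. By Corollary \ref{cor:cusp}, the multiplications by $\Theta$ on $\rM(5,1)$ and on $\rM(5,2)$ are the values of $\mathbf{\Theta}$ at the cusps $1/5$ and $2/5$ of $X_1(5)$.

Our dimension bound does not control three-point classes, since the locus of linked triples is too large. We expect the following extension of Theorem \ref{thm:main}, which would answer Problem \ref{prob} completely.

\begin{conjecture}\label{conj}
The fiberwise quantum cohomology of $\rM(d,1)$ is obtained by $q$-expansion from a finite free algebra over the ring of modular forms for $\Gamma_1(d)$. The expansion of this algebra at the cusp $\chi/d$ is isomorphic to the fiberwise quantum cohomology of $\rM(d,\chi)$.
\end{conjecture}

\end{document}
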